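\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,esint,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\Slit}{\operatorname{Slit}}

\title[The singular set of the no-sign obstacle problem]
{On the measure and the structure of the singular set of the no-sign obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the obstacle problem in $\R^n$ with a positive analytic right hand side and no sign condition on the solution. We prove that the free boundary is an analytic hypersurface outside a closed set which
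\begin{itemize}
\item[(i)] has locally finite $(n-2)$-dimensional Minkowski content, hence locally finite $\cH^{n-2}$ measure,
\item[(ii)] is $\cH^{n-2}$-rectifiable.
\end{itemize}
This extends to every dimension Sakai's theorem that a planar quadrature domain has finitely many singular boundary points. The measure bound appears to be new also for the classical obstacle problem.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that the exterior Newtonian potential of a body continues harmonically across its boundary. How singular can that boundary be? This question underlies the theory of quadrature domains, and it contains the regularity question for the classical obstacle problem. In the plane Sakai answered it by complex analysis: the singularities are isolated. The corresponding statement in $\R^n$ is that they have locally finite $(n-2)$-dimensional measure. We prove this statement, following the strategy devised by Focardi and Spadaro \cite{FoS} for the thin obstacle problem.

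\subsection{The problem}
Let $\Omega\subset\R^n$ be open, $n\ge2$, and let $f>0$ be real analytic in $\Omega$. We consider distributional solutions $u\in C^1(\Omega)$ of
\begin{equation}\label{e:pb}
\Delta u=f\,\chi_{\Omega\setminus\Lambda},\qquad \Lambda:=\{x\in\Omega:\ u(x)=|\nabla u(x)|=0\}.
\end{equation}
The \emph{free boundary} is $\de\Lambda\cap\Omega$. The nonnegative solutions of \eqref{e:pb} are the solutions of the classical obstacle problem. A \emph{blow-up} at a free boundary point $z$ is a limit of $r^{-2}u(z+r\,\cdot)$ along a sequence $r\downarrow0$.

\subsection{A short survey of the literature}\label{s:survey}\

\smallskip
\noindent{\bf A. Regular and singular points.}
We shall use the following results, see \cite{CKS,PSU} for constant $f$ and \cite{PS,ALS} for variable $f$. Solutions are $C^{1,1}_{\rm loc}$. The free boundary is a disjoint union $\Reg\cup\Sigma$, where
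\begin{itemize}
\item[(i)] $\Reg$ is relatively open, and near each of its points $\Lambda$ is the closed region on one side of an analytic hypersurface (for the analyticity see \cite{KN});
\item[(ii)] at each $z\in\Sigma$ every blow-up is a quadratic form $p$ with $\Delta p=f(z)$.
\end{itemize}

\noindent{\bf B. The plane.}
Sakai \cite{Sa1,Sa2} classified the free boundary points for $n=2$. In particular, $\Sigma$ is locally an analytic arc or a point. No such result holds for $f\in C^\infty$ \cite{Sch}.

\smallskip
\noindent{\bf C. Higher dimensions.}
For constant $f$, the set $\Sigma$ is covered by countably many $C^1$ manifolds of dimension at most $n-1$, see \cite{CS} and \cite[Chapter 7]{PSU}. For $u\ge0$ there is a much finer theory \cite{Ca,We,Mo,CSV,FiS,FRS}. Its strongest published result on the size of $\Sigma$ is due to Franceschini and Zato\'n \cite{FZ}: outside a set of Hausdorff dimension at most $n-2$, the set $\Sigma$ lies locally in a $C^\infty$ hypersurface, and $u$ has expansions of every order there. These works do not bound the $\cH^{n-2}$ measure of the set where the free boundary fails to be smooth.

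\subsection{The main results}
We call $z\in\Sigma$ a \emph{slit point} if $\Lambda$ coincides near $z$ with an embedded analytic hypersurface, as for $u=x_n^2/2$. The set $\Slit$ of such points is relatively open in $\Sigma$. Thus
\[
\Sigma^*:=\Sigma\setminus\Slit
\]
is closed in $\Omega$, and the free boundary is an analytic hypersurface away from $\Sigma^*$.

\begin{theorem}\label{t:measure}
Let $u$ solve \eqref{e:pb}. For every compact set $K\subset\Omega$ there is a constant $C$ such that
\[
\big|\{x\in\R^n:\ \dist(x,\Sigma^*\cap K)<r\}\big|\le C\,r^2\qquad\forall\,r\in(0,1).
\]
In particular $\cH^{n-2}(\Sigma^*\cap K)<\infty$. Moreover, $\Slit$ is closed in $\Omega$.
\end{theorem}

\begin{theorem}\label{t:rect}
Let $u$ solve \eqref{e:pb}. Then $\cH^{n-2}$-almost all of $\Sigma^*$ is covered by countably many $C^1$ submanifolds of dimension $n-2$.
\end{theorem}

A bounded open set $D$ is a \emph{quadrature domain} if there is a distribution $T$, compactly supported in $D$, such that $\int_Dh=\langle T,h\rangle$ for all integrable harmonic functions $h$ in $D$.

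\begin{corollary}\label{c:QD}
Let $D\subset\R^n$ be a quadrature domain equal to the interior of its closure. Then $\de D$ is an analytic hypersurface outside a compact $\cH^{n-2}$-rectifiable set of finite $(n-2)$-dimensional Minkowski content.
\end{corollary}

\subsection{Comments on the main results}
The exponent in Theorem~\ref{t:measure} is optimal, as $u=(x_1^2+x_2^2)/4$ shows. Analyticity cannot be replaced by smoothness: solutions of the form $x_n^2+h(x')$, with $h\ge0$ small and smooth, have an arbitrary closed subset of a hyperplane as singular set \cite{FZ}. The constant $C$ depends on $u$, through a vanishing order which we prove to be finite but do not estimate.

\subsection{Concerning the proofs}
The central idea is taken from \cite[\S\S3--4]{FoS}, which builds on \cite{NV,DMSV}. If the frequency of a function $v$ varies little at a point $z$, then Euler's identity $(x-z)\cdot\nabla v=\lambda v$ almost holds. Comparing these identities at different points bounds Jones' numbers by the radial variation of the frequency. A discrete Reifenberg theorem turns this into a measure bound.

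The frequency of $u$ itself tends to $2$ on all of $\Sigma$ and does not distinguish $\Sigma^*$ from $\Slit$. We work instead with $v=u-P$, where $P$ is a \emph{sheet}, that is, an exact solution whose free boundary is a slit. Sheets take the place of the polynomial approximations of \cite{FiS,FRS,FZ}. We choose a new one at each point and scale, so that $v$ is almost even. There are three difficulties, and no comparison principle is available for any of them.

First, the errors made in changing the sheet have to be summable. We show that they decay like a power of the radius, down to a scale below which $\Sigma$ lies in a Lipschitz graph of dimension $n-2$. Second, $v$ has to satisfy the variational identities of a thin obstacle problem with errors that are small relative to its own size. Third, the frequency has to be finite. Here we use the positivity of the moments of $f\chi_\Lambda$. This device goes back to the local Hopf lemma of Baouendi and Rothschild \cite{BR} for linear problems, see also \cite{Be}.

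\subsection{Structure of the paper}
\S\,\ref{s:prelim} contains integral identities and \S\,\ref{s:second} the second order analysis of singular points. Sheets are introduced in \S\,\ref{s:sheets}, and points of infinite order are treated in \S\,\ref{s:uc}. The frequency is studied in \S\,\ref{s:freq} and related to the mean-flatness in \S\,\ref{s:flat}. The main results are proved in \S\,\ref{s:measure} and \S\,\ref{s:rect}. An estimate for spherical means is postponed to the Appendix.

\section{Preliminaries on the no-sign obstacle problem}\label{s:prelim}

\subsection{Notation}
We assume $n\ge3$, since the case $n=2$ follows by adding a mute variable. We write $x=(x',x_n)$. Real balls of $\R^n$ and $\R^{n-1}$ are denoted by $B_r$ and $B_r'$, complex ones by $\BB_r$ and $\BB'_r$. To \emph{rescale} means to pass to $r^{-2}u(y+r\,\cdot)$ and $f(y+r\,\cdot)$.

Set $\mu:=f\chi_\Lambda\,dx$, so that $\Delta u=f-\mu$, and let $G=c_n|x|^{2-n}$ satisfy $-\Delta G=\delta_0$. For an open set $A\Subset\Omega$ put
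\[
U_A:=u-G*(\chi_A\mu),\qquad\text{so that }\ \Delta U_A=f\ \text{ in }A.
\]
We have $\fint_{B_r}|u-U_{B_r}|\le Cr^{2-n}\mu(B_r)$, and $|u-U_A|\le C\mu(A)^{2/n}$ if $f\le2$. Note that $D^2u=0$ a.e.\ on $\Lambda$. For a unit vector $e$ and $v\in W^{2,2}_{\rm loc}$, the identity
$v_{ee}v_{ii}-v_{ei}^2=\de_{ei}(v_ev_i)-\frac12\de_{ee}(v_i^2)-\frac12\de_{ii}(v_e^2)$ gives
\begin{equation}\label{e:null}
\Big|\int\zeta\,\big(v_{ee}\Delta v-|\nabla v_e|^2\big)\Big|\le C\int|D^2\zeta|\,|\nabla v|^2\qquad\forall\,\zeta\in C^2_c .
\end{equation}

\subsection{The frequency function}
As in \cite{FoS}, we use a frequency with a cut-off. Given a centre $z$ and a radius $r$, let
\[
\psi=\big(1-|x-z|^2/r^2\big)_+^2,\qquad \phi=\tfrac16\big(1-|x-z|^2/r^2\big)_+^3,\qquad Zv=(x-z)\cdot\nabla v .
\]
For $v\in C^{1,1}$ define the following functions of $(z,r)$:
\begin{align*}
H_v&=r^{-n}\!\int\psi\,v^2,& T_v&=r^{-n}\!\int\psi\,v\,Zv,& S_v&=r^{-n}\!\int\psi\,(Zv)^2,\\
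D_v&=r^{2-n}\!\int\phi\,|\nabla v|^2,& J_v&=r^{2-n}\!\int\phi\,v\,\Delta v,& K_v&=r^{2-n}\!\int\phi\,Zv\,\Delta v .
\end{align*}
The \emph{frequency} is $I_v:=T_v/H_v$. Recall that, for compactly supported vector fields $Y$,
\begin{equation}\label{e:rellich}
\int (Y\cdot\nabla v)\,\Delta v=\int\tfrac12|\nabla v|^2\operatorname{div}Y-\nabla v\cdot DY\,\nabla v .
\end{equation}
Scaling, the divergence theorem for $\phi v\nabla v$, and \eqref{e:rellich} with $Y=\phi\,(x-z)$ give respectively
\begin{equation}\label{e:id}
rH_v'=2T_v,\qquad T_v=D_v+J_v,\qquad rD_v'=2(S_v-K_v),
\end{equation}
where primes denote derivatives in $r$. By the first identity, $r^nT_v$ is the integral of $v^2$ against a bounded kernel, just as $r^nH_v$ is.

The next two statements are versions of the formulas of Weiss \cite{We} and Monneau \cite{Mo}.

\begin{lemma}\label{l:WM}
Let $z\in\Sigma$, let $P$ be smooth with $P(z)=|\nabla P(z)|=0$ and $\Delta P(z)=f(z)$, and let $v=u-P$. If $|K_v-2J_v|\le Ar^5$ and $J_v\ge-Ar^5$ at $(z,r)$ for all $r\le r_1$, then $r^{-4}H_v(z,r)+6Ar$ is nondecreasing on $(0,r_1]$.
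\end{lemma}

\begin{proof}
Let $W=r^{-4}(D_v-2H_v)$. The $C^1$ limit points of $r^{-2}v(z+r\,\cdot)$ are harmonic quadratic forms, so $W(0^+)=0$. By \eqref{e:id},
\[
rW'=2r^{-4}\big(S_v-4T_v+4H_v+2J_v-K_v\big)\ge-2Ar,
\]
because $S_v-4T_v+4H_v=r^{-n}\int\psi(Zv-2v)^2$. Hence $W\ge-2Ar$, and $r(r^{-4}H_v)'=2W+2r^{-4}J_v\ge-6Ar$.
\end{proof}

\begin{corollary}\label{c:monneau}
Let $z\in\Sigma$, let $p\ge0$ be a quadratic form with $\Delta p=f(z)$, and let $v=u-p(\cdot-z)$. Then $v\Delta v\ge-|v||f-f(z)|$ and $\Delta|v|\ge-|f-f(z)|$. Moreover, for small $r$,
\begin{equation}\label{e:monneau}
s^{-2}\sup_{B_s(z)}|v|\le C\,r^{-2}\Big(\fint_{B_r(z)}v^2\Big)^{1/2}+C_*\,r^{1/2}\qquad\forall\,s\le r/2 .
\end{equation}
Here $C$ is dimensional, while $C_*$ and the range of $r$ are independent of $p$ and locally uniform in $z$.
\end{corollary}

\begin{proof}
We have $\Delta v=f-f(z)-\mu$, and on $\Lambda$ we have $v\le0$ and $Zv=2v$. This gives the first inequality, and the second by Kato's inequality. Since $u\in C^{1,1}_{\rm loc}$, it also gives the hypotheses of Lemma~\ref{l:WM} with a locally uniform $A$. Conclude by the mean value inequality for $|v|$.
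\end{proof}

\section{Second order analysis of singular points}\label{s:second}

\subsection{Points of rank at least two}
A direction of concavity forces the density of $\mu$ to decay. A related decay, caused by a large Hessian, is used in \cite{ALS}.

\begin{lemma}\label{l:decay}
For all $\eta,L>0$ there is $\delta_0>0$ with this property. Let $u$ solve \eqref{e:pb} in $B_2$, and let $a>0$, $\delta\le\delta_0$, $|e|=1$. Assume that $\mu(B_1)\le\delta a$, that $\de_{ee}U_{B_1}\le-\eta a$ in $B_{1/2}$, and that
\begin{equation}\label{e:morrey}
\mu(B_t(x))\le L\,a\,t^{n-3/2}s^{3/2}\qquad\text{for }x\in B_s,\ 0<t\le s\le1 .
\end{equation}
Then $\mu(B_s)\le C\delta a\,s^{n+1}$ for all $s\le1$, with $C$ dimensional.
\end{lemma}

\begin{proof}
Let $s_j=4^{-j}$, $m_j=s_j^{-n}\mu(B_{s_j})$ and $U_j=U_{B_{s_j}}$. We prove by induction that $m_j\le4^{-j}\delta a$. Assume this up to the index $j$. Since $|D^2(U_{i+1}-U_i)|\le Cm_i$ in $B_{s_{i+1}/2}$, we have $\de_{ee}U_j\le-\eta a/2$ in $B_{s_j/2}$ if $\delta_0$ is small.

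Rescale so that $s_j=1$, and let $v=u-U_j=G*(\chi_{B_1}\mu)$. Splitting the convolution at distance $\delta^{1/n}$ and using \eqref{e:morrey}, we get $v\le C(1+L)\,a\,\delta^{1/(2n)}$ in $B_1$. Since $D^2u=0$ a.e.\ on $\Lambda$, we have $v_{ee}\Delta v=\de_{ee}U_j\,\mu$ in $B_1$. Thus \eqref{e:null}, with a cut-off between $B_{1/4}$ and $B_{1/2}$, yields
\[
\tfrac12\eta a\,\mu(B_{1/4})\le C\int_{\R^n}|\nabla v|^2=C\int_{B_1}v\,d\mu\le C(1+L)\,a\,\delta^{1/(2n)}\mu(B_1).
\]
Hence $m_{j+1}\le m_j/4$ if $\delta_0$ is small.
\end{proof}

\begin{proposition}\label{p:rank2}
At every $x_0\in\Sigma$ the blow-up is unique. If it has rank at least two, then near $x_0$ the set $\Sigma$ lies in a Lipschitz graph of dimension $n-2$.
\end{proposition}

\begin{proof}
Let $p=\frac12Ax\cdot x$ be a blow-up. Suppose first that $A$ has a negative eigenvalue, so that its rank is at least two. Along the blow-up sequence $\mu(B_3)\to0$, and $D^2U_{B_1(y)}\to A$ in $B_{1/2}(y)$, uniformly for $y\in B_1$. For one of these rescalings we can therefore apply Lemma~\ref{l:decay} with $a=1$ at every centre $y\in B_1$; condition \eqref{e:morrey} holds because $f$ is bounded. So $\mu$ has density zero throughout $B_1$, and it vanishes there. Thus $u$ is analytic near $x_0$, and the implicit function theorem applied to $\{\nabla u=0\}$ concludes the proof in this case.

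Suppose now that $p\ge0$, and let $\eps>0$. Choose $r$ with $C_*r^{1/2}\le\eps$ and $|u(x_0+\cdot)-p|\le\eps r^2$ in $B_{2r}$. For $z\in\Sigma$ close to $x_0$, \eqref{e:monneau} applied to $f(z)p/f(x_0)$ gives
\begin{equation}\label{e:cont}
|u(z+x)-p(x)|\le C\eps|x|^2\qquad\text{for }|x|<r/2 .
\end{equation}
With $z=x_0$ this proves uniqueness. Comparing \eqref{e:cont} at two points $z,\tilde z$ in the ball $B_{|z-\tilde z|}(z)$, we get $|A(z-\tilde z)|\le C\eps|z-\tilde z|$. For small $\eps$ this gives the Lipschitz graph.
\end{proof}

\subsection{Points of rank one}
Denote the blow-up at $z$ by $p_z=\frac12A_zx\cdot x$. In this subsection
\begin{equation}\label{e:normal}
0\in\Sigma,\qquad f(0)=1,\qquad p_0=x_n^2/2 .
\end{equation}
By \eqref{e:cont}, $A_z\to e_n\otimes e_n$ as $z\to0$ in $\Sigma$. For $z$ near $0$, let $\nu_z$ be the unit eigenvector of $A_z$ for the largest eigenvalue with $\nu_z\cdot e_n>0$, and let $b(z)$ be the second largest singular value of $A_z$. Set
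\[
\bar p_z(x)=\tfrac12f(z)(x\cdot\nu_z)^2,\qquad \omega(z,r)=r^{-2}\fint_{B_r}|u(z+\cdot)-p_z| .
\]
Then $|p_z-\bar p_z|\le Cb(z)|x|^2$. By \eqref{e:cont}, $\omega(z,r)$ and $b(z)$ tend to $0$ as $(z,r)\to0$.

\begin{proposition}\label{p:rate}
For every $\eta>0$ there are $\alpha\in(0,1/4]$ and $C$ such that $\omega(z,r)\le\eta\,b(z)+Cr^\alpha$ for all $z\in\Sigma$ near $0$ and all small $r$.
\end{proposition}

\begin{proof}
Let $a=\omega(z,r)+b(z)+r^{1/4}$. By iteration it suffices to show the following: for each $\eta'>0$ there is $\theta\in(0,1)$ such that $\omega(z,\theta r)\le\eta'a$ whenever $|z|$ and $r$ are small. Rescale and rotate so that $B_r(z)$ becomes $B_1$ and $\nu_z=e_n$. The derivatives of $f$ up to order two, and the last term of \eqref{e:monneau}, are then $o(a)$ as $r\to0$. The constants $C$ below are dimensional.

\smallskip
\noindent{\bf 1.}
Let $v=u-\bar p_z$. By Corollary~\ref{c:monneau}, $|v|\le Ca|x|^2$ in $B_{1/2}$, and so $|x_n|\le C\sqrt a\,|x|$ on $\Lambda\cap B_{1/2}$. The function $(|x'|^2-(n-1)x_n^2)|x|^{-n-2}$ is harmonic away from $0$, and it is at least $|x|^{-n}/2$ on $\Lambda\cap B_{1/2}$. Multiply it by a cut-off supported in $B_{1/2}\setminus B_t$ and equal to $1$ on $B_{1/4}\setminus B_{2t}$. Testing $\Delta v=f-f(0)-\mu$ with the product and letting $t\to0$, we obtain
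\begin{equation}\label{e:dini}
\int_{B_{1/4}}|x|^{-n}\,d\mu\le Ca .
\end{equation}

For $i<n$, the continuous function $\de_iv=\de_iu$ vanishes on $\Lambda$, so $\Delta|\de_iv|\ge-|\nabla f|$. With Caccioppoli's inequality for $v$ this gives $|\de_iv|\le Cas$ in $B_s$ for $s\le1/4$. Now test the equation with a cut-off of horizontal width $t$ and vertical width $\sqrt{ts}$. Integrate by parts once in $x'$ and twice in $x_n$. This gives \eqref{e:morrey} for $s\le1/16$, with $L$ dimensional.

\smallskip
\noindent{\bf 2.}
For $s\le1/16$ let $A(s)=D^2U_{B_s}(0)$, a matrix with trace $f(0)$, and let
\[
k(s)=as+\int_{B_{1/4}}\min\Big\{\frac s{|x|},\frac{|x|}s\Big\}|x|^{-n}\,d\mu .
\]
Clearly $\mu(B_s)\le k(s)s^n$. Since $u$ and $\nabla u$ vanish at $0$, we have $|U_{B_s}(0)|+s|\nabla U_{B_s}(0)|\le Ck(s)s^2$. The third derivatives of $U_{B_{1/4}}$ are at most $Ca$ in $B_{1/8}$, and $U_{B_s}-U_{B_{1/4}}$ is the potential of the restriction of $\mu$ to $B_{1/4}\setminus B_s$. Hence $s|D^3U_{B_s}|\le Ck(s)$ in $B_{s/2}$, and
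\begin{equation}\label{e:taylor}
\sup_{B_{s/2}}|D^2U_{B_s}-A(s)|+s^{-2}\fint_{B_{s/2}}\big|u-\tfrac12A(s)x\cdot x\big|\le Ck(s).
\end{equation}
By \eqref{e:dini}, $k(s)\to0$ as $s\to0$. So $A(s)\to A_z$, and
\begin{equation}\label{e:drift}
|A(s)-A_z|\le C\int_{B_s}|x|^{-n}\,d\mu .
\end{equation}

\noindent{\bf 3.}
Fix $0<\delta\ll\eta''\ll1$. By \eqref{e:dini}, $\sum_{j\ge4}k(2^{-j})\le Ca$. So there are $\theta=\theta(n,\delta)$ and $s\in[4\theta,1/16]$ with $k(s)\le\delta a$.

Suppose that all eigenvalues of $A(s)$ are at least $-\eta''a$. Then there is a quadratic form $p\ge0$ with $\Delta p=f(0)$ and $|D^2p-A(s)|\le C\eta''a$. On $B_{s/2}$ the function $|u-p|$ is at most $Cas^2$, and its mean is at most $C\eta''as^2$. By \eqref{e:monneau}, $|u-p|\le(C\sqrt{\eta''}+o(1))\,a|x|^2$ in $B_{s/4}$. The same bound follows for $p_z-p$, and hence for $u-p_z$.

Otherwise, by \eqref{e:taylor}, Lemma~\ref{l:decay} applies in $B_s$ and gives $\int_{B_s}|x|^{-n}d\mu\le C\delta a$. Then $k(t)\le C\delta a$ for all $t\le s$. By \eqref{e:taylor} and \eqref{e:drift}, $\fint_{B_{t/2}}|u-p_z|\le C\delta at^2$ for these $t$.

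In both cases $\omega(z,\theta r)\le\eta'a$, provided $\eta''$ and $r$ are small.
\end{proof}

\begin{corollary}\label{c:dich}
There are $\alpha\in(0,1/4]$ and $C,C_0>0$ such that, setting
\[
\eps(y,r):=b(y)+r^\alpha,
\]
the following holds for $y\in\Sigma$ near $0$ and small $r$.
\begin{itemize}
\item[(i)] $|u(y+\cdot)-\bar p_y|\le C\eps(y,r)\,r^2$ in $B_r$.
\item[(ii)] If $z\in\Sigma\cap B_r(y)$, then $b(z)+|\nu_y-\nu_z|+r^{-1}|(z-y)\cdot\nu_y|\le C\eps(y,r)$.
\item[(iii)] If $b(y)\ge C_0r^\alpha$, then $\Sigma\cap B_r(y)$ lies in a $1$-Lipschitz graph of dimension $n-2$.
\end{itemize}
\end{corollary}

\begin{proof}
Use Proposition~\ref{p:rate} with a small dimensional $\eta$. Item (i) follows from the mean value inequality. Next compare $p_y(\cdot-y)$ and $p_z(\cdot-z)$ in $B_{|y-z|}(y)$. We get
\[
|A_y-A_z|+\frac{|A_y(z-y)|}{|z-y|}\le C(n)\eta\,\big(b(y)+b(z)\big)+C|z-y|^\alpha .
\]
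Since $|b(y)-b(z)|\le|A_y-A_z|$, the right hand side can be replaced by $b(y)/100+C|z-y|^\alpha$. This gives (ii). Under the hypothesis of (iii), with $C_0$ large, it also gives $|A_y(z-\tilde z)|\le\frac12b(y)|z-\tilde z|$ for all $z,\tilde z\in\Sigma\cap B_r(y)$. So the projection of $z-\tilde z$ on the two leading singular directions of $A_y$ has length at most $|z-\tilde z|/2$.
\end{proof}

\section{Sheets}\label{s:sheets}

\begin{definition}
A \emph{sheet} in $B_r(y)$ is a solution of $\Delta P=f$ in $B_r(y)$ such that $P$ and $\nabla P$ vanish on some hypersurface meeting $B_{r/2}(y)$. The \emph{excess} of $u$ is
\[
\cE(y,r):=\inf\Big\{\sup_{B_r(y)}|u-P|:\ P\text{ is a sheet in }B_r(y)\Big\}.
\]
A function $U$ is \emph{$\kappa$-flat} in $B_1$ if $|U-x_n^2/2|\le\kappa$ in $B_1$ and $f$ extends holomorphically to $\BB_1$ with $|f-1|\le\kappa$. Flatness in other balls is defined by rescaling.
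\end{definition}

In this section $\kappa$ is smaller than a dimensional threshold and all constants are dimensional. Even and odd parts refer to the variable $x_n$.

\subsection{Construction of sheets}
We use the linear Cauchy--Kovalevskaya theorem with its standard bounds. Let $U$ be $\kappa$-flat with $\Delta U=f$ in $B_1$. The solution of $\Delta V=f$ with zero Cauchy data on $\{x_n=0\}$ is within $C\kappa$ of $x_n^2/2$ on a fixed complex ball, and $U-V$ is harmonic. Hence $U$ extends holomorphically to a dimensional ball $\BB_{2c_0}$, where $|U-x_n^2/2|\le C\kappa$. For $\xi\in\BB'_{c_0}$, the function $\de_nU(\xi,\cdot)$ has a unique zero $\gamma_U(\xi)$ of modulus less than $c_0$. The function $\gamma_U$ is holomorphic, real at real points, and bounded by $C\kappa$. Set
\[
F_U(\xi):=U(\xi,\gamma_U(\xi)).
\]
Since $F_U$ is a critical value, for a harmonic $h$ such that $U+h$ is also flat we have
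\begin{equation}\label{e:crit}
F_{U+h}(\xi)-F_U(\xi)=\int_0^1h\big(\xi,\gamma_{U+th}(\xi)\big)\,dt .
\end{equation}

If $P$ is a $\kappa$-flat sheet, then $\{\de_nP=0\}\cap B_{4/5}$ is a connected analytic graph, and so $P$ vanishes on all of it. Thus $F_P\equiv0$, and in $B_{3/4}$ we can write $P=d^2/2$ with $\|d-x_n\|_{C^3}\le C\kappa$. In particular, $P$ remains a sheet in every smaller ball whose concentric half meets this graph.

\begin{lemma}\label{l:sheet}
There is $c_1>0$ such that the following holds for $\kappa$-flat solutions $U,\tilde U$ of $\Delta U=f$ in $B_1$, with $m=\sup_{B_1}|U-\tilde U|$.
\begin{itemize}
\item[(i)] $|\gamma_U-\gamma_{\tilde U}|+|F_U-F_{\tilde U}|\le Cm$ in $\BB'_{c_0}$.
\item[(ii)] There is a sheet $P$ in $B_{c_1}$, vanishing on the graph of $\gamma_U$, with $|U-P|\le C\sup_{\BB'_{c_0/2}}|F_U|$.
\item[(iii)] If $U$ and $\tilde U$ are sheets, the even part of $U-\tilde U$ is bounded by $C\kappa m$ in $B_{c_1}$.
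\end{itemize}
\end{lemma}

\begin{proof}
The harmonic function $U-\tilde U$ is bounded by $Cm$ in $\BB_{2c_0}$, which gives (i). For (ii), subtract from $U$ the harmonic function $h$ with $h=F_U$ and $\de_nh=0$ on the graph of $\gamma_U$. In (iii), on the complex graph of $\gamma_U$ we have $|U-\tilde U|=|\tilde U|\le Cm^2$ by (i). Hence $|U-\tilde U|\le C\kappa m$ on $\BB'_{c_0}\times\{0\}$. The even part is the harmonic function with this trace and zero normal derivative.
\end{proof}

\subsection{The difference between a solution and a sheet}
In the next three lemmas $u$ is a $\kappa$-flat solution of \eqref{e:pb} in $B_1$, $P$ is a $\kappa$-flat sheet, and
\[
v=u-P,\qquad E=\sup_{B_1}|v|\le2\kappa .
\]
We have $\Delta v=-\mu$. On $\Lambda\cap B_{3/4}$ we have $v=-d^2/2$ and $\nabla v=-d\,\nabla d$. Therefore $v\Delta v\ge0$ and $|v|$ is subharmonic in $B_{3/4}$, and
\begin{equation}\label{e:basic}
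|d|\le\sqrt{2E}\ \text{ on }\Lambda\cap B_{3/4},\qquad\mu(B_{2/3})\le CE,\qquad\int_{B_{2/3}}|\nabla v|^2\le CE^2 .
\end{equation}

\begin{lemma}\label{l:errors}
We have $\int_{B_{1/2}}v\Delta v\le C\sqrt\kappa\,E^2$. Moreover, for $z\in B_{1/4}$ and $r\le1/4$,
\begin{equation}\label{e:KJ}
|K_v(z,r)-2J_v(z,r)|\le C\Big(\frac{|d(z)|}r+\kappa r\Big)\,r^{2-n}\int_{B_r(z)}|\nabla v|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Since $|\Delta v|\le2$, the gradient estimate on balls of radius $\sqrt E$ gives $|\nabla v|\le C\sqrt E$ in $B_{2/3}$. For $i<n$ we have $v_{ii}\Delta v=P_{ii}\,\mu$ and $|P_{ii}|\le C\kappa$. So \eqref{e:null} and \eqref{e:basic} give $\int_{B_{3/5}}|\nabla v_i|^2\le C\kappa E$. On $\Lambda\cap B_{3/4}$ we have $P\le Cv_n^2$. With a cut-off $\zeta$ between $B_{1/2}$ and $B_{3/5}$, it follows that
\begin{align*}
\int\zeta\,v\Delta v\le-C\int\zeta\,v_n^2\,\Delta v
&=\frac C3\int\zeta_n\,v_n^3-C\sum_{i<n}\int\zeta\,v_n^2\,v_{ii}\\
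&\le CE^{5/2}+CE^{3/2}(\kappa E)^{1/2}\le C\sqrt\kappa\,E^2 .
\end{align*}

For \eqref{e:KJ}, let $Y=(Zd-d)\,\nabla d/|\nabla d|^2$. On $\Lambda$ we have $Zv-2v=Y\cdot\nabla v$, so $K_v-2J_v=r^{2-n}\int\phi\,(Y\cdot\nabla v)\Delta v$. Taylor's formula gives $|D(\phi Y)|\le C(|d(z)|/r+\kappa r)$, and we apply \eqref{e:rellich}.
\end{proof}

Let $c_2=c_1/4$.

\begin{lemma}\label{l:quadratic}
If $0\in\Sigma$, there is a sheet $\tilde P$ in $B_{c_2}$ with $|u-\tilde P|\le CE|x|^2$ in $B_{c_2}$.
\end{lemma}

\begin{proof}
Assume first that $d(0)=0$. Then $m:=\sup_{B_1}|v|/|x|^2$ is finite. By Caccioppoli's inequality and \eqref{e:KJ}, Lemma~\ref{l:WM} applies with $A=C\kappa m^2$. So $r^{-4}H_v(0,r)\le CE^2+C\kappa m^2$ for $r\le1/4$. Since $|v|$ is subharmonic, $m^2\le CE^2+C\kappa m^2$, and hence $m\le CE$.

In general let $\delta=|\nabla P(0)|\le C\kappa$, so that $P(0)\le C\delta^2$. The function $U=P-P(0)-\nabla P(0)\cdot x$ satisfies $\gamma_U(0)=0$ and $|F_U|\le C\delta$. Lemma~\ref{l:sheet}(ii) gives a sheet $\tilde P$ vanishing at $0$, with $|P-\tilde P|\le C\delta$ in $B_{c_1}$. By the first case, $|u-\tilde P|\le C(E+\delta)|x|^2$. The gradient estimate for the harmonic function $P-\tilde P$ in $B_s$ now gives $\delta\le CE/s+C(E+\delta)s$. Taking $s$ small and dimensional, we get $\delta\le CE$.
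\end{proof}

\begin{lemma}\label{l:even}
There is a sheet $\tilde P$ in $B_{c_2}$ such that $|u-\tilde P|\le CE$ and the odd part of $u-\tilde P$ has $L^1(B_{c_2})$ norm at most $C\sqrt\kappa\,E$.
\end{lemma}

\begin{proof}
Write $v=h+G*(\chi_{B_{1/2}}\mu)$. By \eqref{e:basic}, the harmonic function $h$ is bounded by $CE$ in $B_{1/4}$. Since $|x_n|\le\sqrt{2\kappa}$ on $\Lambda$ and $\nabla G\in L^1_{\rm loc}$, the odd part of the potential has $L^1(B_1)$ norm at most $C\sqrt\kappa E$. Let $h^o$ be the odd part of $h$. It vanishes on $\{x_n=0\}$, so \eqref{e:crit}, used in $B_{1/4}$, gives $|F_{P+h^o}|\le C\kappa E$. Lemma~\ref{l:sheet}(ii) provides a sheet $\tilde P$ within $C\kappa E$ of $P+h^o$.
\end{proof}

\section{Points of infinite order}\label{s:uc}

The following result will make the frequency finite at points of $\Sigma^*$.

\begin{proposition}\label{p:uc}
Assume \eqref{e:normal}. If $\cE(0,r)=O(r^j)$ as $r\to0$ for every $j$, then $0\in\Slit$.
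\end{proposition}

\subsection{A moment estimate}
For $F$ holomorphic near $0\in\C^{n-1}$, let $\ell_k(F)$ be the coefficient of $\rho^{2k}$ in $\fint_{\mathbb S^{n-2}}F(\rho\vartheta)\,d\vartheta$. We extend $G$ to complex arguments by $G(x)=c_n(x\cdot x)^{(2-n)/2}$, with the bilinear product. The next lemma is proved in the Appendix.

\begin{lemma}\label{l:positive}
There are dimensional $\kappa_1,c>0$ with this property. Let $x'\in\R^{n-1}\setminus\{0\}$, and let $\gamma$ be holomorphic in $\BB'_{2|x'|}$, real at real points, with $|\nabla\gamma|\le\kappa_1$. Then, for all $k\ge1$,
\[
\ell_k\Big(\xi\mapsto G\big(x'-\xi,\ \gamma(x')-\gamma(\xi)\big)\Big)\ge\frac ck\,|x'|^{2-n-2k}.
\]
\end{lemma}

In the next lemma it is essential that $M$ is arbitrary while $\theta$ and $C$ do not depend on it.

\begin{lemma}\label{l:moment}
There are dimensional $\theta\in(0,1)$ and $C$, and for every $M\ge1$ there is $\kappa_M>0$, such that the following holds. Let $0<\eps\le\kappa\le\kappa_M$ and $\sigma\in(0,\theta)$. Let the solution $u$ and the sheet $P$ be $\kappa$-flat in $B_1$, with
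\[
|\gamma_P(0)|\le\kappa\sigma,\qquad\sup_{B_r}|u-P|\le\eps r^2\quad\forall\,r\in[\sigma,1].
\]
Then, for every integer $1\le k\le M\log(1/\eps)$,
\[
\cE(0,\theta)\le C\big(2^{-k}+\sigma^{-4k}\,\cE(0,\sigma)\big)^{2/n}.
\]
\end{lemma}

\begin{proof}
Write $\gamma=\gamma_P$, $\cE=\cE(0,\sigma)\le\eps\sigma^2$ and $X=2^{-k}+\sigma^{-4k}\cE$. We may assume $X\le1$. Fix a small $\delta\le1/(40M)$; the number $\kappa_M$ will be small in terms of $\delta$ and $M$. Constants $C_\delta$ may depend on $\delta$, the others are dimensional.

\smallskip
\noindent{\bf 1.}
Let $r_0=c_0/8$ and $\sigma/2\le r\le r_0$. The hypotheses give $\mu(B_r)\le C\eps r^n$ and $|x_n-\gamma(x')|\le C\sqrt\eps\,r$ on $\Lambda\cap B_r$. The function $h_r=U_{B_r}-P$ is harmonic in $B_r$, with $\fint_{B_r}|h_r|\le C\eps r^2$. So $U_{B_r}$ is $C\kappa$-flat in $B_{r/2}$, and $F_r:=F_{U_{B_r}}$ is defined and bounded by $C$ in $\BB'_{c_0r/2}$.

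We need $F_r$ also on the set
\[
\mathcal D_r=\{\rho\vartheta:\ \rho\in\C,\ |\rho|\le(1-2\delta)r,\ \vartheta\in\mathbb S^{n-2}\}.
\]
Let $x$ be real with $|x|\ge(1-\delta)r$, and let $\varphi$ be the angle between $x$ and $(\vartheta,0)$. The bilinear square of $x-(\rho\vartheta,0)$ equals $(|x|-\rho e^{i\varphi})(|x|-\rho e^{-i\varphi})$, which has modulus at least $\delta^2|x|^2$. Hence $G(x-\cdot)$ extends holomorphically to the $\delta^3r$-neighbourhood of $\mathcal D_r\times\{0\}$, which is star-shaped, and is bounded there by $C_\delta|x|^{2-n}$. By Poisson's formula, averaged over radii in $((1-\delta)r,r)$, the function $h_r$ extends to the same set and is bounded by $C_\delta\eps r^2$. Moreover $|\gamma|\le C\kappa r$ on $\mathcal D_r$. By the implicit function theorem, $\gamma_{P+h_r}$ and $F_r$ continue holomorphically to a neighbourhood of $\mathcal D_r$, and $|\gamma_{P+h_r}-\gamma|\le C_\delta\eps r$. The same applies to any harmonic function in $B_r$ that obeys the same bound as $h_r$.

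\smallskip
\noindent{\bf 2.}
Choose radii $r_0>r_1>\dots>r_l=\sigma/2$ with $r_{j+1}\ge(1-\delta)r_j$, and let $A_j=B_{r_j}\setminus B_{r_{j+1}}$. Then $h_{r_{j+1}}-h_{r_j}=G*(\chi_{A_j}\mu)$. By \eqref{e:crit} and Step 1, for $\xi\in\mathcal D_{r_{j+1}}$,
\[
F_{r_{j+1}}(\xi)-F_{r_j}(\xi)=\int_{A_j}G\big(x'-\xi,\gamma(x')-\gamma(\xi)\big)\,d\mu(x)+R_j(\xi),
\]
with $|R_j|\le C_\delta\sqrt\eps\,r_j^{2-n}\mu(A_j)$. Indeed, we have only changed the last argument of $G$, by at most $C_\delta\sqrt\eps\,r_j$. Cauchy's estimate gives
\[
|\ell_k(R_j)|\le C_\delta\sqrt\eps\,(1-2\delta)^{-4k}\,r_j^{2-n-2k}\mu(A_j)\le C_\delta\,\eps^{1/4}\int_{A_j}|x|^{2-n-2k}\,d\mu,
\]
because $(1-2\delta)^{-4k}\le e^{10\delta k}\le\eps^{-1/4}$. If $\kappa_M$ is small, then $C_\delta\eps^{1/4}\le c/(2k)$, with $c$ as in Lemma~\ref{l:positive}. We apply that lemma and sum over $j$:
\[
m_k:=\int_{B_{r_0}\setminus B_{\sigma/2}}|x|^{2-n-2k}\,d\mu\le Ck\,\big(|\ell_k(F_{\sigma/2})|+|\ell_k(F_{r_0})|\big).
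\]

Comparing $u$ with almost optimal sheets in $B_\sigma$, we get $\mu(B_{\sigma/2})\le C\sigma^{n-2}\cE$. By Lemma~\ref{l:sheet}(i) we also get $|F_{\sigma/2}|\le C\cE$ in $\BB'_{c_0\sigma/4}$. As $\sigma<\theta\le c_0/4$, it follows that $m_k\le Ck(\sigma^{-4k}\cE+C^{2k})$. For a small dimensional $\theta_0\le r_0$ we conclude that
\begin{equation}\label{e:mk}
\theta_0^{2k}m_k+\mu(B_{\theta_0})\le CX .
\end{equation}

\noindent{\bf 3.}
We claim that $|F_{\theta_0}|\le CX$ in $\BB'_{c_0\theta_0/8}$. On this ball, the homogeneous parts of $F_{\theta_0}$ of degree $i>2k$ sum to at most $C4^{-2k}$. For $i\le2k$, take radii $\sigma/2=s_0<\dots<s_l=\theta_0$ with $s_{j+1}\le2s_j$. By Lemma~\ref{l:sheet}(i),
\[
|F_{s_{j+1}}-F_{s_j}|\le Cs_j^{2-n}\mu(B_{s_{j+1}}\setminus B_{s_j})\qquad\text{in }\BB'_{c_0s_j/2}.
\]
On $\BB'_{c_0\theta_0/8}$, the part of degree $i$ of this difference obeys the same bound multiplied by $2^{-i}(\theta_0/s_{j+1})^{2k}$. The sum over $i\le 2k$ and $j$ is at most $C\theta_0^{2k}m_k$. The parts of $F_{\sigma/2}$ of degree at most $2k$ contribute at most $C\sigma^{-2k}\cE$. The claim follows from \eqref{e:mk}.

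Lemma~\ref{l:sheet}(ii), used in $B_{\theta_0/4}$, gives a sheet within $CX$ of $U_{B_{\theta_0}}$ in $B_\theta$, where $\theta:=c_1\theta_0/4$. Finally, $|u-U_{B_{\theta_0}}|\le CX^{2/n}$ by \eqref{e:mk}.
\end{proof}

\subsection{Proof of Proposition~\ref{p:uc}}
Let $Q=6/(\theta c_1c_2)$. A dimensional constant $M$ will be fixed in Step 3. We then take $\kappa$ much smaller than $\kappa_M$, and finally $L_0$ large. After a dilation, $u$ is $\kappa$-flat in $B_4$ and $\cE(0,4)$ is as small as we wish. Define
\[
g(x')=\Big|\min_{|t|\le1}u(x',t)\Big|+\cH^1\big(\{t\in[-1,1]:(x',t)\in\Lambda\}\big),\qquad g(y',s)=\sup_{B'_s(y')}g .
\]
We may assume that $g\le e^{-L_0}$ in $B'_1$ and $\mu(B_2)\le e^{-L_0}$. Put
\[
L_j=2^jL_0,\qquad\rho_j=2^{-j}/(32Q),\qquad R_0=1,\qquad R_{j+1}=R_j-8Q\rho_j>1/2 .
\]
We show by induction that $g\le e^{-L_j}$ in $B'_{R_j}$. Then $g=0$ in $B'_{1/2}$. So near $0$ we have $\mu=0$, the function $u$ is analytic, and $\Lambda$ is the graph of $\gamma_u$, as required.

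Assume the bound up to the index $j$, and write $L=L_j$, $\rho=\rho_j$, $R=R_j$. Any fixed power of $1/\rho$ is smaller than any fixed positive power of $e^L$, uniformly in $j$, once $L_0$ is large.

\smallskip
\noindent{\bf 1.}
Let $U=U_{B'_R\times(-1,1)}$, so that $|u-U|\le Ce^{-2L/n}$. Consider a point $x$ with $|x'|\le R-\rho$ and $|x_n|\le1$. For $i<j$, the part of $\mu$ over $B'_{R_i}\setminus B'_{R_{i+1}}$ has mass at most $Ce^{-L_i}$ and distance at least $\rho_{i+1}$ from $x$. The part in $B_2\cap\{|x'|\ge1\}$ has distance at least $\rho_0$. Comparing $U$ with $U_{B_2}$, we get
\[
|D^2U(x)-e_n\otimes e_n|\le C\kappa+C\sum_ie^{-L_i}\rho_i^{-n}\le C\kappa .
\]
Thus the minimum points of $U(x',\cdot)$ form a graph of slope at most $C\kappa$. The minimum value is $O(e^{-2L/n})$ and has bounded second derivatives, so its gradient is $O(e^{-L/n})$ in $B'_{R-2\rho}$. The set $\Lambda$ and the minimum points of $u(x',\cdot)$ lie within $Ce^{-L/n}$ of this graph.

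Let $y$ be a point within $Ce^{-L/n}$ of the graph, with $|y'|\le R-3Q\rho$. By the above, $u$ is $C\kappa$-flat in $B_s(y)$ for $e^{-L/(2n)}\le s\le Q\rho$. For these $s$ we have, with a dimensional $\beta_0>0$,
\begin{equation}\label{e:equiv}
\cE(y,c_1s)\le C\,g(y',s)^{\beta_0},\qquad\text{and}\qquad g(y',s/2)\le C\,\cE(y,s)^{1/2}\quad\text{if }\cE(y,s)\le\kappa s^2 .
\end{equation}
The second inequality follows by comparing $u$ with almost optimal sheets. For the first, $U_{B_s(y)}$ is within $Cg(y',s)^{2/n}$ of $u$, so its critical value function $F$ obeys this bound at real points. By the two constants theorem, $|F|\le Cg(y',s)^{\beta_0}$ on the complex ball of radius $c_0s/2$. Now apply Lemma~\ref{l:sheet}(ii).

\smallskip
\noindent{\bf 2.}
We claim that there is $\beta\in(0,1)$, dimensional and independent of $M$, such that for $|y'|\le R-3Q\rho$ and $\lambda,\lambda'\ge L$
\begin{equation}\label{e:three}
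g(y',Q\rho)\le e^{-\lambda},\quad g(y',\rho)\le e^{-\lambda'}\quad\Longrightarrow\quad g(y',3\rho)\le e^{-\beta\min\{\lambda',M\lambda\}} .
\end{equation}
For $y'=0$ we claim that the first hypothesis alone gives $g(0,3\rho)\le e^{-\beta M\lambda}$.

By \eqref{e:equiv} there is a sheet within $Ce^{-\beta_0\lambda}$ of $u$ in $B_{c_1Q\rho}(y)$, and $\cE(y,c_1\rho)\le Ce^{-\beta_0\lambda'}$. The zero set of this sheet passes within $Ce^{-L/n}+Ce^{-\beta_0L/2}$ of $y$. So Lemma~\ref{l:moment} applies in $B_{c_1Q\rho}(y)$, with $\sigma=1/Q$ and $\eps=e^{-\beta_0\lambda/2}$. Take $k=\lfloor c\min\{\lambda',M\lambda\}\rfloor$, with $c$ dimensional and so small that $k\le M\log(1/\eps)$ and $Q^{4k}\le e^{\beta_0\lambda'/2}$. The conclusion of the lemma and \eqref{e:equiv} give \eqref{e:three}.

If $y'=0$, take $y=0$ and first replace the sheet by that of Lemma~\ref{l:quadratic}. Then Lemma~\ref{l:moment} applies in $B_{c_1c_2Q\rho}$ with the same $\eps$ and with every $\sigma$. Let $\sigma\to0$ for fixed $k=\lfloor cM\lambda\rfloor$. The term containing $\sigma$ disappears, because the excess vanishes to infinite order at $0$.

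\smallskip
\noindent{\bf 3.}
Set $q=2/\beta$ and $M=q^{Q+1}$. Consider the statement
\[
(S_\tau)\qquad g(x')\le\exp\big(-L\max\{1,q^{(\tau-|x'|)/\rho}\}\big)\quad\text{for all }x'\in B'_R .
\]
It holds for $\tau=0$. Suppose it holds for some $\tau\le R-5Q\rho$. Let $|x'|\le\tau+\rho$ and $\lambda_0=Lq^{(\tau-|x'|)/\rho}$. Put $y'=x'-2\rho x'/|x'|$ if $|x'|\ge2\rho$, and $y'=0$ otherwise. Step 2 applies with $\lambda=\max\{L,q^{-Q}\lambda_0\}$ and, in the first case, $\lambda'=\max\{L,q\lambda_0\}$. It gives $g(x')\le e^{-2\lambda_0}$. Hence the statement holds with $\tau+\rho\log2/\log q$ in place of $\tau$.

After finitely many steps, $(S_\tau)$ holds for some $\tau\ge R-5Q\rho$. This gives $g\le e^{-2L}$ in $B'_{R_{j+1}}$ and completes the induction.\qed

\section{Main estimates on the frequency}\label{s:freq}

From now until the end of \S\,\ref{s:cover} we assume \eqref{e:normal} and $0\in\Sigma^*$. All points of $\Sigma$ considered are close to $0$ and all radii are small. Constants may depend on $u$.

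\subsection{The frequency at one scale}
Fix $R_1=\max\{40,2/c_1\}$ and $R=R_1/c_2$. Let $y\in\Sigma$, and let $\iota_y$ be the reflection in the hyperplane $y+\nu_y^\perp$. Rotate $\nu_y$ to $e_n$ and divide $u$ and $f$ by $f(y)$. By Corollary~\ref{c:dich}(i), $u$ is then $C\eps(y,r)$-flat in $B_{Rr}(y)$. So is the sheet vanishing on $y+\nu_y^\perp$, and hence $\cE(y,Rr)\le C\eps(y,r)r^2$. Apply Lemma~\ref{l:even} to a sheet within $2\cE(y,Rr)$ of $u$. We obtain a function $v_{y,r}$ such that $u-v_{y,r}$ is a sheet in $B_{R_1r}(y)$ and
\begin{equation}\label{e:model}
|v_{y,r}|\le C\,\cE(y,Rr),\qquad\fint_{B_{R_1r}(y)}|v_{y,r}-v_{y,r}\circ\iota_y|\le C\,\eps(y,r)^{1/2}\,\cE(y,Rr).
\end{equation}
If the excess vanishes, then $u$ is itself a sheet and we take $v_{y,r}=0$.

\begin{definition}
The pair $(y,r)$ is \emph{$M$-good} if $0<\cE(y,Rr)^2\le M\,H_{v_{y,r}}(y,r)$. Whenever $H_{v_{y,r}}(y,r)>0$ we set $N(y,r):=I_{v_{y,r}}(y,r)\ge0$.
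\end{definition}

\begin{lemma}\label{l:scale}
Let $M\ge1$ and $t\in(0,1/2)$. There are $L=L(M)$, $C=C(M,t)$ and $\eps_1=\eps_1(M,t)>0$ with this property. Let $(y,r)$ be $M$-good with $\eps:=\eps(y,r)\le\eps_1$, and write $v=v_{y,r}$, $\cE=\cE(y,Rr)$. Then the following holds for every $z\in\Sigma\cap B_r(y)$.
\begin{itemize}
\item[(i)] For $s\in[tr,4r]$ we have $H_v(z,s)\ge\cE^2/C$ and $I_v(z,s)\le L$. For $s_1\le s_2$ in this range,
\begin{equation}\label{e:mono}
\Big|I_v(z,s_2)-I_v(z,s_1)-\int_{s_1}^{s_2}\frac{2}{s^{n+1}H_v(z,s)}\int\psi\,\big(Zv-I_v(z,s)\,v\big)^2dx\,ds\Big|\le C\sqrt\eps .
\end{equation}
\item[(ii)] For $s\in[tr,r/2]$ we have $|N(z,s)-I_v(z,s)|\le C\sqrt\eps$.
\item[(iii)] If $tr\le s\le r/(4R)$ and $I_v(z,r)\le L'$, then $(z,s)$ is $M(L')$-good, where $M(L'):=C(n)(4R)^{2L'+2}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Lemma~\ref{l:errors} and \eqref{e:basic}, used in $B_{R_1r}(y)$, give $|J_v|+|K_v|\le C\sqrt\eps\,\cE^2$ at $(z,s)$. We also have $|T_v|\le C(n)\cE^2$. By \eqref{e:id},
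\[
I_v=\frac{D_v}{H_v}+\frac{J_v}{H_v},\qquad
s\Big(\frac{D_v}{H_v}\Big)'=\frac2{H_v}\Big(S_v-\frac{T_v^2}{H_v}\Big)+\frac{2\,(J_vI_v-K_v)}{H_v},
\]
and $S_v-T_v^2/H_v=s^{-n}\int\psi(Zv-I_vv)^2$. So \eqref{e:mono} holds on any subinterval where $H_v\ge c\,\cE^2$, with a constant depending also on $c$.

Now $H_v(z,4r)\ge c(n)H_v(y,r)\ge c(n)\cE^2/M$, whence $I_v(z,4r)\le L-1$ for some $L=L(M)$. Take $c=\frac12c(n)(t/4)^{2L}/M$ and let $s$ decrease from $4r$ to $tr$. As long as $H_v\ge c\,\cE^2$, we have $I_v\le L$ if $\eps_1$ is small. Then $sH_v'=2I_vH_v$ gives $H_v\ge2c\,\cE^2$. By continuity these bounds hold on all of $[tr,4r]$.

(ii) For small $\eps_1$, almost optimal sheets in $B_{Rr}(y)$ restrict to sheets in $B_{Rs}(z)$, so $\cE(z,Rs)\le\cE$. Thus $h=v-v_{z,s}$ is bounded by $C\cE$, and it is the difference of two $C\eps$-flat sheets in $B_{R_1s}(z)$. By Lemma~\ref{l:sheet}(iii), $|h+h\circ\iota_z|\le C\eps\cE$ in $B_s(z)$.

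By Corollary~\ref{c:dich}(ii), $\iota_y$ and $\iota_z$ differ by at most $C\eps r$ on $B_{4r}(y)$. Together with \eqref{e:model} and the gradient bound in \eqref{e:basic}, this gives $\fint_{B_s(z)}|h-h\circ\iota_z|\le C\sqrt\eps\,\cE$. Therefore $\fint_{B_s(z)}|v^2-v_{z,s}^2|\le C\sqrt\eps\,\cE^2$. So the values of $H$, and those of $T$, for the two functions differ by at most $C\sqrt\eps\,\cE^2$ at $(z,s)$. We conclude by (i).

(iii) By \eqref{e:mono}, $I_v(z,\cdot)\le L'+1$ on $[s,r]$. Since $|v|$ is subharmonic,
\[
\cE(z,Rs)^2\le\sup_{B_{Rs}(z)}v^2\le C(n)H_v(z,4Rs)\le C(n)(4R)^{2L'+2}H_v(z,s).
\]
By the proof of (ii), $0<H_v(z,s)\le2H_{v_{z,s}}(z,s)$. In particular $\cE(z,Rs)>0$.
\end{proof}

\subsection{A monotone quantity}
Let $\lambda\le1/4$ be a power of $2$. It is dimensional and will be chosen in \S\,\ref{s:cover}. Call $(y,r)$ \emph{tame} if $b(y)\ge C_0(10r)^\alpha$. In that case $\Sigma\cap B_{10r}(y)$ lies in a $1$-Lipschitz graph of dimension $n-2$. Call $(z,s)$ \emph{admissible} if $b(z)\le C_1s^\alpha$; then $\eps(z,s)\le(C_1+1)s^\alpha$. By Corollary~\ref{c:dich}(ii) we can fix $C_1$ so large that $(z,s)$ is admissible in each of these cases:
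\begin{itemize}
\item $s\ge|z|$;
\item $z\in B_{10r}(y)$ and $s\ge\lambda r$, for some pair $(y,r)$ that is not tame.
\end{itemize}

\begin{proposition}\label{p:bound}
There are $M$ and $C$, and arbitrarily small radii $r_*>0$, such that the following holds. For all $z\in\Sigma_0:=\Sigma\cap\overline B_{r_*}$ and all $s=2^{-j}r_*$, $j\ge0$, with $(z,s)$ admissible, the pair $(z,s)$ is $M$-good, $N(z,s)\le C$, and
\begin{equation}\label{e:almost}
N(z,s/2)\le N(z,s)+Cs^{\alpha/2}.
\end{equation}
\end{proposition}

\begin{proof}
By Proposition~\ref{p:uc}, $\cE(0,\cdot)$ does not vanish to infinite order. Hence there are $M_0$ and arbitrarily small $r$ with $\cE(0,Rr)<M_0\,\cE(0,r/4)$. Since $\cE(0,r/4)^2\le\sup_{B_{r/4}}v_{0,r}^2\le CH_{v_{0,r}}(0,r)$, these pairs $(0,r)$ are $CM_0^2$-good. Let $L=L(CM_0^2)$ and $M=M(L+2)$, in the notation of Lemma~\ref{l:scale}. Choose an integer $m$ with $2^m\ge4R$, and set $t=4^{-m}$, $r_*=2^{-m}r$ and $s_j=2^{-j}r_*$.

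Lemma~\ref{l:scale} at $(0,r)$ shows that $(z,s_j)$ is $M$-good and $N(z,s_j)\le L+1$ for $0\le j\le m$. Let $j\ge m$, and suppose that $(z,s_i)$ is admissible and $M$-good, with $N(z,s_i)\le L+2$, for all $i\le j$. Items (i) and (ii) of the lemma at $(z,s_i)$ give \eqref{e:almost} for these radii, with $C$ independent of $r$. Summing, $N(z,s_{j+1})\le L+1+Cr_*^{\alpha/2}\le L+2$ if $r$ is small. Item (iii) at $(z,s_{j+1-m})$ shows that $(z,s_{j+1})$ is $M$-good. The proposition follows by induction.
\end{proof}

We call the radii $2^{-j}r_*$ \emph{dyadic}. For $z\in\Sigma_0$ and admissible dyadic $s$, set $\Theta(z,s):=N(z,s)+C_2s^{\alpha/2}$. By \eqref{e:almost} we can choose $C_2$ so that, for such $s<r_*$,
\begin{equation}\label{e:Theta}
\Theta(z,2s)-\Theta(z,s)\ge|N(z,2s)-N(z,s)|+s^{\alpha/2}.
\end{equation}
If there is a smallest admissible dyadic radius, extend $\Theta(z,\cdot)$ as a constant below it. Then $\Theta$ is nonnegative, bounded, and nondecreasing in the radius.

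\section{Mean-flatness and frequency function}\label{s:flat}

\subsection{Limit profiles}
Let $(y_i,16r_i)$ be $M$-good pairs with $\eps(y_i,r_i)\to0$, and let $O_i$ be rotations with $O_ie_n=\nu_{y_i}$. By \eqref{e:basic}, a subsequence of
\[
w_i(x)=\frac{v_{y_i,16r_i}(y_i+r_iO_ix)}{\cE(y_i,16Rr_i)}
\]
converges weakly in $W^{1,2}(B_{64})$ and strongly in $L^2(B_{64})$. We call its limit $w$ a \emph{profile}. It is even in $x_n$ by \eqref{e:model}, and it is harmonic off $\{x_n=0\}$. By goodness $w\not\equiv0$, so $w$ vanishes on no open set.

\begin{lemma}\label{l:profile}
Every profile satisfies $|w|\le C|x|^2$ near $0$. There is no hyperplane $\Pi\ni0$ such that $|w|\le C\dist(\cdot,\Pi)^2$ near $0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:quadratic}, $|w_i+h_i|\le C|x|^2$ on a fixed ball, where $h_i$ is a normalized difference of two sheets and is uniformly bounded. By Lemma~\ref{l:sheet}(iii), the limit points of $h_i$ are odd near $0$. Taking even parts gives the first claim. If the second failed, then $w$ would have zero Cauchy data on a piece of $\Pi$ that lies either in the open upper half ball or on its flat boundary. In both cases $w\equiv0$.
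\end{proof}

\subsection{Control of the flatness by the frequency}
The next proposition plays the role of the mean-flatness estimate in \cite[\S4]{FoS}. We project Euler's identity onto the orthogonal complement of $v$, which removes the unknown homogeneity and gives a pointwise bound.

\begin{proposition}\label{p:flat}
If $r_*$ is small enough, there is $C$ with this property. Let $y\in\Sigma_0$, let $r\le r_*/16$ be dyadic, and assume that $(y,r)$ is not tame. Then there is an affine plane $V$ of dimension $n-2$ such that
\[
\dist(z,V)^2\le C\,r^2\,\big(\Theta(z,8r)-\Theta(z,4r)\big)\qquad\forall\,z\in\Sigma_0\cap B_r(y).
\]
\end{proposition}

\begin{proof}
Let $v=v_{y,16r}/\cE(y,16Rr)$, and use coordinates in which $B_r(y)$ is the unit ball. Apply Lemma~\ref{l:scale}(i) and (ii) between the radii $4r$ and $8r$, and use \eqref{e:Theta}. For every $z\in\Sigma_0\cap B_r(y)$ we find a number $I_z$ with
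\begin{equation}\label{e:euler}
\|(x-z)\cdot\nabla v-I_z\,v\|^2_{L^2(B_1)}\le C\,\big(\Theta(z,8r)-\Theta(z,4r)\big).
\end{equation}
Let $\pi$ be the orthogonal projection of $L^2(B_1)$ onto $v^\perp$. The map $\Phi(z)=\pi\big((x-z)\cdot\nabla v\big)$ is affine in $z\in\R^n$, and $\|\Phi(z)\|^2$ is at most the left hand side of \eqref{e:euler}.

We claim that the linear part of $\Phi$ has two singular values bounded below by a constant $c>0$. Granting this, project $\Phi$ onto the two corresponding directions in $L^2(B_1)$, and let $V$ be the zero set of the resulting affine map to $\R^2$. Then $\|\Phi(z)\|\ge c\dist(z,V)$, which proves the proposition.

If the claim failed, there would be $M$-good pairs with $\eps\to0$ along which the second singular value tends to $0$. Since $\|v\|_{L^2(B_1)}$ is bounded below, we would get a profile $w$, a hyperplane $\Pi\ni0$ and a linear form $l$ with $e\cdot\nabla w=l(e)\,w$ in $B_1$ for all $e\in\Pi$. Then $w(x+e)=\exp(l(e))\,w(x)$ for small $x$ and small $e\in\Pi$. The bound $|w|\le C|x|^2$ would give $|w|\le C\dist(\cdot,\Pi)^2$ near $0$, contradicting Lemma~\ref{l:profile}.
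\end{proof}

\subsection{Almost homogeneous solutions}
We fix such a radius $r_*$. The following rigidity statement corresponds to the dichotomy in \cite[\S5]{FoS}.

\begin{proposition}\label{p:rigid}
For every $\tau>0$ there is $\delta>0$ with this property. Let $y\in\Sigma_0$, let $r\le\delta r_*$ be dyadic, and assume that $(y,r)$ is not tame. If $a\in\R$ and $\Theta(y,r)<a-\tau$, then the set
\[
\big\{z\in\Sigma_0\cap B_{5r}(y):\ a-\delta\le\Theta(z,\lambda r)\le\Theta(z,r)\le a\big\}
\]
lies within $\lambda r$ of an affine plane of dimension $n-3$.
\end{proposition}

\begin{proof}
Suppose this fails along a sequence with $\delta_i\to0$. Each of the sets contains $n-1$ points, each at distance at least $\lambda r_i$ from the affine span of the previous ones. Pass to a subsequence along which $a_i\to a$, the functions $w_i$ converge to a profile $w$, and the rescaled points converge. Their limits $z_0,\dots,z_{n-2}$ span an affine plane $V$ of dimension $n-2$, and $V\subset\{x_n=0\}$ by Corollary~\ref{c:dich}(ii).

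By Lemma~\ref{l:scale}, the frequency of $w_i$ at each of these points tends to $a$, uniformly for radii in $[\lambda,1]$. So the integral in \eqref{e:mono} tends to $0$, and $(x-z_j)\cdot\nabla w=a\,w$ near $z_j$. By analyticity this identity holds in both half balls. Thus $w$ is invariant in the directions of $V$, and homogeneous of degree $a$ about the points of $V$.

Suppose that $0\notin V$. Every point of $\{x_n=0\}$ near $0$ is the image of $0$ under a dilation about $z_0$ with ratio near $1$, followed by a small translation along $V$. So $|w|\le C|x|^2$ improves to $|w|\le Cx_n^2$ near $0$, contradicting Lemma~\ref{l:profile}. Hence $0\in V$ and $I_w(0,1)=a$. By Lemma~\ref{l:scale}(ii), $\Theta(y_i,r_i)\to a$, which is a contradiction.
\end{proof}

\section{The measure of the singular set}\label{s:measure}

Let $k=n-2$. The mean-flatness of a measure $\nu$ is defined by
\[
\beta_\nu^2(y,s)=\inf_V\ s^{-k-2}\int_{B_s(y)}\dist(z,V)^2\,d\nu(z),
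\]
where $V$ ranges over the affine $k$-planes. We use the discrete Reifenberg theorem of Naber and Valtorta \cite[Theorem 3.4]{NV}, in the form given by Mi\'skiewicz.

\begin{theorem}[{\cite[Theorem 1.1]{Mi}}]\label{t:reif}
Let $B_{s_i}(z_i)\subset B_2$ be disjoint balls and $\nu=\sum_is_i^k\delta_{z_i}$. If
\[
\int_{B_t(x)}\int_0^t\beta_\nu^2(y,s)\,\frac{ds}s\,d\nu(y)\le J\,t^k\qquad\forall\,B_t(x)\subset B_2,
\]
then $\nu(B_1)\le C(n)\max\{1,J^{1/2}\}$.
\end{theorem}

\subsection{The covering argument}\label{s:cover}
The following is a variant of the inductive coverings in \cite{NV,FoS}.

\begin{proposition}\label{p:count}
There is $C$ such that, for $0<\varrho\le r$, every $\varrho$-separated subset of $\Sigma_0$ with diameter at most $r$ has at most $C(r/\varrho)^k$ points.
\end{proposition}

\begin{proof}
A small $\tau$ will be fixed in Step 2. Let $\delta$ be given by Proposition~\ref{p:rigid}, and let $\bar r\le\min\{\delta,2^{-7}\}\,r_*$ be dyadic. It suffices to treat dyadic $\varrho\le r\le\bar r$. Fix $\varrho$. For $a\in\R$, let $\Xi(a)$ be the supremum of $(\varrho/r)^k\,\#X$ over all dyadic $r\in[\varrho,\bar r]$ and all $\varrho$-separated sets $X\subset\Sigma_0$ such that
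\[
\operatorname{diam}X\le r,\qquad\Theta(z,64r)\le a\quad\forall\,z\in X .
\]
This number is finite, and it vanishes for $a<0$. We prove that
\begin{equation}\label{e:rec}
\Xi(a)\le C\,\Xi(a-\delta)+C
\end{equation}
with $C$ independent of $\varrho$. Since $\Theta$ is bounded, the proposition follows.

\smallskip
\noindent{\bf 1.}
Let $X$ and $r$ be as above. For $z\in X$, let $s_z$ be the largest dyadic $s\in[\varrho,r]$ for which one of the following holds: $s=\varrho$, or $(z,s)$ is tame, or $\Theta(z,s)<a-\tau$. By Vitali's lemma there are points $z_i\in X$, with radii $s_i=s_{z_i}$, such that the balls $B_{s_i}(z_i)$ are disjoint and the balls $B_{5s_i}(z_i)$ cover $X$. If $s_z=r$ for some $z$, we take that ball alone. We claim that
\begin{equation*}
\sum_is_i^k\le C(n)\,r^k .
\end{equation*}

\noindent{\bf 2.}
To prove the claim we may assume that all $s_i<r$. Then, for dyadic $s\in(s_i,64r]$, the pair $(z_i,s)$ is not tame and $a-\tau\le\Theta(z_i,s)\le a$. Let $\nu=\sum_is_i^k\delta_{z_i}$ and
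\[
\mathcal A=\sup\big\{s^{-k}\nu(B_s(z_i)):\ i\text{ arbitrary},\ s\ge s_i\big\}<\infty .
\]
Only radii $s\le2r$ matter in this supremum.

Let $y$ be one of the centres and let $s\le8r$ be dyadic. Either $B_s(y)$ contains no other centre, and then $\beta_\nu(y,s)=0$, or by disjointness every centre $z\in B_s(y)$, including $y$, has $s_z<s$. In both cases Proposition~\ref{p:flat} gives
\[
\beta_\nu^2(y,s)\le C\,s^{-k}\int_{B_s(y)\cap\{s_z<s\}}\big(\Theta(z,8s)-\Theta(z,4s)\big)\,d\nu(z).
\]
Let $t\le4r$. Integrate over $y\in B_t(x)$, use Fubini's theorem, and sum over dyadic $s\le2t$. For each $z$ the sum of the increments of $\Theta$ telescopes and is at most $\tau$. Hence
\[
\int_{B_t(x)}\int_0^t\beta_\nu^2(y,s)\,\frac{ds}s\,d\nu(y)\le C\tau\mathcal A\;\nu\big(B_{3t}(x)\cap\{s_z<2t\}\big)\le C\tau\mathcal A^2\,t^k .
\]
For $s\in[s_i,2r]$, the balls of the family centred in $B_s(z_i)$ are contained in $B_{2s}(z_i)$. Applying Theorem~\ref{t:reif} to them, we get $\mathcal A\le C(n)\max\{1,(C\tau)^{1/2}\mathcal A\}$. For small $\tau$ this gives $\mathcal A\le C(n)$, and the claim follows.

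\smallskip
\noindent{\bf 3.}
Let $X_i=X\cap B_{5s_i}(z_i)$. If $s_i\le64\varrho/\lambda$, or if $(z_i,s_i)$ is tame, then $\#X_i\le C(n,\lambda)(s_i/\varrho)^k$.

Otherwise $\Theta(z_i,s_i)<a-\tau$. By Proposition~\ref{p:rigid}, the points of $X_i$ with $\Theta(z,\lambda s_i)\ge a-\delta$ can be split into $C(n)\lambda^{1-k}$ sets of diameter at most $\lambda s_i$. Each of these has at most $\Xi(a)(\lambda s_i/\varrho)^k$ points. The other points of $X_i$ can be split into $C(n,\lambda)$ sets of diameter at most $\lambda s_i/64$. Each of these has at most $\Xi(a-\delta)(s_i/\varrho)^k$ points. Summing over $i$ and using the claim, we obtain
\[
\Xi(a)\le C(n)\,\lambda\,\Xi(a)+C(n,\lambda)\big(\Xi(a-\delta)+1\big).
\]
We choose $\lambda$, depending only on $n$, so that $C(n)\lambda\le1/2$. This proves \eqref{e:rec}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:measure}}
Let $x_0\in\Sigma^*$. We claim that $x_0$ has a neighbourhood in which every $\varrho$-separated subset of $\Sigma$, with $\varrho<1$, has at most $C\varrho^{2-n}$ points. If the blow-up at $x_0$ has rank at least two, this follows from Proposition~\ref{p:rank2}. If it has rank one, we reduce to \eqref{e:normal} by a rigid motion and by dividing $u$ and $f$ by $f(x_0)$, and we use Proposition~\ref{p:count}.

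Finitely many of these neighbourhoods cover $\Sigma^*\cap K$, and the volume bound follows. None of them contains a slit point, since near such a point $\Sigma$ has dimension $n-1$. So $\Slit$ does not accumulate at $\Sigma^*$, and it is closed in $\Omega$.\qed

\section{Structure of the singular set $\cH^{n-2}$-a.e.}\label{s:rect}

We use the following case of the criterion of Azzam and Tolsa.

\begin{theorem}[{\cite[Theorem 1.1]{AT}}]\label{t:AT}
Let $Y\subset\R^n$ be a Borel set with $\cH^k(Y)<\infty$, and let $\nu$ be the restriction of $\cH^k$ to $Y$. If $\int_0^1\beta_\nu^2(y,s)\,\frac{ds}s<\infty$ for $\nu$-a.e.\ $y$, then $Y$ is $\cH^k$-rectifiable.
\end{theorem}

\subsection{Proof of Theorem~\ref{t:rect}}
The statement is local, and by Proposition~\ref{p:rank2} it is enough to consider the set $\Sigma_0$ of \S\,\ref{s:freq}. Near a point with $b>0$, this set lies in a Lipschitz graph of dimension $k$, by Corollary~\ref{c:dich}(iii). It remains to treat the closed set $Y=\Sigma_0\cap\{b=0\}$, at whose points no pair is tame.

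By Proposition~\ref{p:count}, the restriction $\nu$ of $\cH^k$ to $Y$ satisfies $\nu(B_s(z))\le Cs^k$. Proposition~\ref{p:flat} and Fubini's theorem give, with sums over dyadic $s\le r_*/16$,
\begin{align*}
\sum_s\int\beta_\nu^2(y,s)\,d\nu(y)
&\le C\sum_s\int\frac{\nu(B_s(z))}{s^k}\,\big(\Theta(z,8s)-\Theta(z,4s)\big)\,d\nu(z)\\
&\le C\,\nu(Y)\sup\Theta<\infty .
\end{align*}
We conclude by Theorem~\ref{t:AT}.\qed

\subsection{Proof of Corollary~\ref{c:QD}}
Let $u=G*(T-\chi_D)$ in $\Omega=\R^n\setminus\operatorname{spt}T$, with the logarithmic kernel if $n=2$. For $y\notin D$, the function $G(\cdot-y)$ and its first derivatives are harmonic and integrable in $D$. So $u=|\nabla u|=0$ outside $D$. Since $\Delta u=\chi_D$ in $\Omega$, the set $\Lambda\cap D$ is null, and $u$ solves \eqref{e:pb} with $f=1$.

The set $\de D$ is a compact subset of the free boundary. Each of its points is a limit of exterior points of $D$, so it is not a slit point. Near a regular point, $\Lambda$ is the closure of its interior and therefore coincides with $\R^n\setminus D$. Now apply Theorems~\ref{t:measure} and \ref{t:rect}.\qed

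\appendix
\section{Spherical means of the Newtonian kernel}

\begin{proof}[Proof of Lemma~\ref{l:positive}]
By scaling we may assume that $x'=e$ is a unit vector. Let $m=(n-2)/2$ and, with bilinear squares,
\[
\Phi_0(\xi)=\big((\xi-e)^2\big)^{-m},\qquad\Phi(\xi)=\big((\xi-e)^2+(\gamma(\xi)-\gamma(e))^2\big)^{-m}.
\]

\noindent{\bf 1. The flat case.}
We have $\Phi_0(\rho\vartheta)=\sum_jC^m_j(\vartheta\cdot e)\rho^j$, where $C_j^m$ are the Gegenbauer polynomials. The mean over the equator $\{x_n=0\}$ of a spherical harmonic $Y$ of degree $j$ on $\mathbb S^{n-1}$ equals $Y(e_n)\,C_j^m(0)/C_j^m(1)$. By Stirling's formula,
\[
\ell_k(\Phi_0)=\frac{C^m_{2k}(0)^2}{C^m_{2k}(1)}=\Big(\frac{\Gamma(k+m)}{\Gamma(m)\,k!}\Big)^2\,\frac{\Gamma(2m)\,(2k)!}{\Gamma(2k+2m)}\ge\frac ck .
\]
It remains to show that $|\ell_k(\Phi-\Phi_0)|\le C\kappa_1^2/k$.

\smallskip
\noindent{\bf 2. A change of contour.}
Write $\vartheta=\cos\varphi\,e+\sin\varphi\,\omega$, where $\omega\in\R^{n-1}$ is a unit vector orthogonal to $e$. Up to a dimensional factor, $\ell_k(\Phi-\Phi_0)$ is the average over $\omega$ of the integral of the holomorphic form
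\[
(\Phi-\Phi_0)(\rho\vartheta)\,\rho^{-2k-1}\sin^{n-3}\varphi\;d\rho\wedge d\varphi
\]
over the cylinder $\{|\rho|=e^{-T}\}\times[0,\pi]$, with $T$ large. For $(t,s)\in(\R/2\pi\mathbb Z)\times[0,\pi]$, let $a$ and $b$ be the distances of $t+s$ and $t-s$ from $2\pi\mathbb Z$. With $h=1/100$, define a Lipschitz chain $\mathcal C_T$ by
\[
\rho=\exp\big(-T+it+h(a+b)\big),\qquad\varphi=s-2ih(a-b).
\]
For large $T$, letting $h$ decrease to $0$ deforms $\mathcal C_T$ into the initial cylinder while $\rho\vartheta$ stays near $0$. Since $a=b$ for $s\in\{0,\pi\}$, the boundary of each of these chains lies in the complex curves $\{\varphi=0\}$ and $\{\varphi=\pi\}$. The form vanishes on these curves.

Let $A=\rho e^{i\varphi}-1$ and $B=\rho e^{-i\varphi}-1$. For $\xi=\rho\vartheta$ we have
\[
(\xi-e)^2=AB,\qquad|\xi-e|^2=\tfrac12\big(|A|^2+|B|^2\big),\qquad2i\rho\sin\varphi=A-B .
\]
On $\mathcal C_T$ we have $A+1=\exp(-T+3ha-hb+i(t+s))$, and symmetrically for $B$. In particular $|\xi|<2$ for all $T>0$. Now $|-T+3ha-hb|+a$ is comparable to $T+a+b$, and so is the symmetric expression. Hence \emph{both} $|A|$ and $|B|$ are comparable to
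\[
\varsigma:=\min\{1,T+a+b\},
\]
with absolute constants. Therefore $|(\gamma(\xi)-\gamma(e))^2/(AB)|\le C\kappa_1^2\le1/2$ if $\kappa_1$ is small. It follows that $\Phi_0$ and $\Phi$ continue analytically along the family $(\mathcal C_T)_{T>0}$, with $|\Phi-\Phi_0|\le C\kappa_1^2\,\varsigma^{2-n}$. By Stokes' theorem we may integrate over $\mathcal C_{1/k}$.

\smallskip
\noindent{\bf 3. Conclusion.}
On $\mathcal C_{1/k}$ the parametrization has bounded derivatives, $|\rho|$ is comparable to $1$, $|\sin\varphi|\le C\varsigma$, and $|\rho|^{-2k}\le Ce^{-2hk(a+b)}$. Thus
\[
|\ell_k(\Phi-\Phi_0)|\le C\kappa_1^2\int_0^\pi\!\!\int_0^\pi\frac{e^{-2hk(a+b)}}{a+b}\,da\,db\le\frac{C\kappa_1^2}k .\qedhere
\]
\end{proof}

\end{document}
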